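\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remas}[theo]{Remarks}
\def\eps{\varepsilon}
\def\xC{\mathbf{C}}
\def\xR{\mathbf{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Completeness of resonant states on generic asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Take an even asymptotically hyperbolic manifold which is analytic near conformal infinity, or a compact perturbation of an odd dimensional Euclidean space. Add to the metric, or to the potential, a small smooth random perturbation carried by a bounded open set $\Omega$. We prove that almost surely the continued resolvent, cut off in $\Omega$, grows barely faster than a polynomial in the whole complex plane, away from its poles. It follows that the resonant states are complete in $\Omega$, that the expansion of waves over all resonances converges there, and that the number of resonances obeys a Weyl lower bound. Nothing is assumed about the geodesic flow. The proof combines an estimate at infinity, uniform in the spectral parameter, with an identity relating the square of the Green function to the second derivatives of the logarithm of a determinant.
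\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

This note asks whether there are enough resonant states to describe waves, as eigenfunctions do on a compact manifold. When an asymptotically hyperbolic metric is analytic near infinity, Zuily \cite{Zu} proved that each resonant state has an analytic radiation pattern (see also \cite{GZ}, \cite{PV}). For even metrics J\'ez\'equel \cite{J} then obtained the optimal upper bound on the number of resonances. We show that generically the resonant states form a complete system and that this bound is attained. General references are \cite{DZ} and \cite{Z2}.

\subsubsection{Resonant states}
Let $(M,g_0)$ be a smooth connected Riemannian manifold of dimension $d=n+1\geq2$, of one of the following two types.

\smallskip
(H) $M$ is the interior of a compact manifold with boundary, and near $\partial M$
\[
g_0=\frac{dy_1^2+h(y_1^2)}{y_1^2},
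\]
where $h(x)$ is an analytic family of real analytic metrics on $\partial M$. We put $x=y_1^2$ and $E_0=n^2/4$.

(E) $M=\xR^d$ with $d$ odd, and $g_0$ is Euclidean outside a compact set. We put $x=e^{-2|z|}$ for $z\in\xR^d$, and $E_0=0$.
\smallskip

In both cases the sets $\{x<c\}$, with $c$ small, are neighborhoods of infinity. Let $g$ be a smooth metric equal to $g_0$ near infinity, let $V\in C_0^\infty(M)$ be real, and set
\[
P=-\Delta_g-E_0+V,\qquad R(\lambda)=(P-\lambda^2)^{-1},\qquad U(t)=\frac{\sin t\sqrt P}{\sqrt P}.
\]
The family $R(\lambda):L^2_{\rm comp}\to H^2_{\rm loc}$ continues meromorphically from $\im\lambda\gg1$ to $\xC$, with poles of finite rank. In case (H) the function $x^{i\lambda/2-n/4}R(\lambda)f$ is smooth near $\partial M$, up to the boundary, when $x$ is used as the normal coordinate. For these facts see \cite{MM}, \cite{Gu}, \cite{V} and \cite[Chapters 4 and 5]{DZ}.

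The poles are the \emph{resonances}, and we denote their set by $\mathcal R$. A \emph{resonant wave} at $\lambda_0\in\mathcal R$ is a function
\[
w(t)=\Res_{\lambda=\lambda_0}\big(e^{-i\lambda t}p(\lambda)R(\lambda)f\big),\qquad f\in C_0^\infty(M),\quad p\text{ a polynomial}.
\]
It solves $(\partial_t^2+P)w=0$. We call $w(0)$ a \emph{resonant state}, so generalized states are included. The multiplicity of $\lambda_0$ is the dimension of the space spanned by its resonant states.

\subsubsection{Generic perturbations}
Fix a nonempty relatively compact open set $\Omega\subset M$ and a real $V_0\in C_0^\infty(M)$. Fix also a nondecreasing function $\nu:[1,\infty)\to[1,\infty)$ with
\[
\nu(r)\to\infty,\qquad \nu(r^2)\leq2\nu(r).
\]
Thus $\nu(r)=O(\log r)$, and $\nu$ may grow as slowly as one likes.

Let $\varphi\in C_0^\infty((-1,1))$ be nonnegative and equal to $1$ near $0$. For each integer $k$ such that $2^{-k}$ is less than $1$ and less than the injectivity radius on $\overline\Omega$, let $Z_k$ be a maximal $2^{-k}$-separated subset of $\{z\in\Omega:\dist(z,\partial\Omega)>2^{-k}\}$. For $z\in Z_k$ put
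\[
\varphi_{k,z}=2^{-k\nu(2^k)}\,\varphi\big(2^k\dist(\cdot,z)\big).
\]
Choose smooth real symmetric $2$-tensors $S_1,\dots,S_L$ which span all symmetric $2$-tensors at each point of $\overline\Omega$. We consider either of the two models
\begin{align}
g&=g_0+\eps\sum_{k,z,l}\omega_{k,z,l}\,\varphi_{k,z}S_l, & V&=V_0,\label{metric}\\
V&=V_0+\eps\sum_{k,z}\omega_{k,z}\,\varphi_{k,z}, & g&=g_0.\label{potential}
\end{align}
The coordinates of $\omega$ are independent and uniformly distributed in $[-1,1]$, and $\eps>0$ is any sufficiently small number. The perturbation is smooth, supported in $\overline\Omega$, and $O(\eps)$ in every $C^m$ norm. It does not depend on $\lambda$.

\begin{theo}\label{t:res}
In both models the following holds for almost every $\omega$. For every $A>0$ and $\chi\in C_0^\infty(M)$ there is $C$ such that, if $|\lambda|\geq C$ and $\dist(\lambda,\mathcal R)\geq|\lambda|^{-A}$, then
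\begin{align}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}&\leq|\lambda|^{C\nu(|\lambda|)}&&\text{if }\supp\chi\subset\Omega,\label{in}\\
\|\chi R(\lambda)\chi\|_{L^2\to L^2}&\leq e^{C|\lambda|}&&\text{in general}.\label{out}
\end{align}
\end{theo}

There is no restriction on $\im\lambda$ in these bounds. This is what gives our main result, in which $\hat\psi(\lambda)=\int e^{-i\lambda t}\psi(t)\,dt$.

\begin{theo}\label{t:comp}
In both models the following holds for almost every $\omega$.

$(i)$ The Cauchy data $(w(0),\partial_tw(0))$ of the resonant waves span a dense subspace of $C^\infty(\Omega)\times C^\infty(\Omega)$. In particular the resonant states span a dense subspace of $C^\infty(\Omega)$.

$(ii)$ There are radii $r_j\in[j,j+1]$ such that, for every $\chi\in C_0^\infty(\Omega)$ and every $\psi\in C_0^\infty((0,\infty))$ in a Gevrey class,
\[
\int\psi(t)\,\chi U(t)\chi\,dt=-i\lim_{j\to\infty}\sum_{\lambda_0\in\mathcal R,\ |\lambda_0|<r_j}\Res_{\lambda=\lambda_0}\big(\hat\psi(\lambda)\chi R(\lambda)\chi\big)
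\]
in operator norm.

$(iii)$ For every compact $K\subset M$ there is $t_K$ such that, for $f\in L^2(K)$ and $t>t_K$, the function $U(t)f|_K$ lies in the closed span of the resonant states in $L^2(K)$.
\end{theo}

In $(iii)$ the set $\Omega$ may be an arbitrarily small ball far from $K$. Letting $\Omega$ exhaust $M$ instead gives a global statement.

\begin{coro}\label{c:baire}
In case {\rm (H)}, let $\mathcal G$ be the space of smooth metrics $g$ such that $g-g_0$ vanishes to infinite order at $\partial M$, with the $C^\infty(\overline M)$ topology. For $g$ in a residual subset of $\mathcal G$, the resonant states of $-\Delta_g-n^2/4$ span a dense subspace of $C^\infty(M)$.
\end{coro}

\begin{remas}
1. Completeness on the support of a potential goes back, in dimension one, to Regge \cite{Re}; see \cite{Be} for an explicit model with exponential ends. In higher dimension the expansions of Lax--Phillips \cite{LP} are asymptotic and require nontrapping. Those of Tang--Zworski \cite{TZ} and Burq--Zworski \cite{BZ} allow trapping, but involve only resonances near the real axis. We know of no earlier completeness theorem for smooth metrics or potentials without separation of variables.

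2. In case (E), the general bound away from the resonances is $\exp(|\lambda|^{d+o(1)})$, see \cite{DZ}. Polynomial bounds below the real axis have been proved in strips or logarithmic regions under hypotheses on the flow, for instance in \cite{DyZa}, \cite{BD}, \cite{Cu}.

3. The results are generic. We do not decide completeness for a prescribed metric. Some hypothesis is needed, since $\xR^3$ and $\mathbf H^3$ have no resonances.
\end{remas}

\subsubsection{Distribution of resonances}
Let $N(r)$ be the number of resonances, with multiplicity, such that $|\lambda|\leq r$ and $\im\lambda\geq-(\log r)^3$. Let $v_d$ be the volume of the unit ball of $\xR^d$.

\begin{theo}\label{t:count}
In both models the following holds for almost every $\omega$.

$(i)$ $\displaystyle\liminf_{r\to\infty}r^{-d}N(r)\geq2(2\pi)^{-d}v_d\vol_g(\Omega)$.

$(ii)$ If some geodesic ray of $g$ stays in a compact subset of $\Omega$, there is $C$ such that for every large $r$ there is a resonance with $r/4\leq\re\lambda\leq2r$ and $\im\lambda\geq-C\nu(r)$.
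\end{theo}

\begin{remas}
1. The exponent $d$ in $(i)$ is optimal \cite{J}, \cite{DZ}. A lower bound of this order is known for surfaces with hyperbolic ends \cite{GuZ}. Generic maximal \emph{order of growth} was proved in \cite{CH} for Euclidean potentials and in \cite{BCHP} for metrics which are hyperbolic near infinity; see also \cite{DV} for potentials in a ball. Part $(ii)$ is a generic form of the Lax--Phillips principle that trapping creates resonances near the real axis. It needs no closed geodesic.

2. The closest work in method is that of Sj\"ostrand \cite{S1}, \cite{S2}, who proved semiclassical Weyl laws under random potentials depending on the semiclassical parameter. He also uses the symmetry of the operator and estimates a determinant as a holomorphic function of the perturbation. Our additional observation is that the Hessian of the logarithm of the determinant is essentially $-G(z,z')G(z',z)=-G(z,z')^2$, where $G$ is the Green function. The determinant may be as large as $\exp(|\lambda|^C)$, but its logarithmic derivatives are polynomially bounded at most points.
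\end{remas}

\section{Proofs}

\subsection{Preliminaries}
Throughout, $r$ is a large parameter, $C$ and $c$ are positive constants independent of $r$, and $s_j$ denotes the $j$-th singular value. The first lemma is a classical consequence of the inequalities of Jensen and Borel--Carath\'eodory.

\begin{lemm}\label{cartan}
Let $f$ be holomorphic in $|\zeta|\leq8\rho$ with $|f|\leq e^m$, where $m\geq1$. Assume that $|f(\zeta_0)|\geq e^{-m}$ for some $|\zeta_0|\leq\rho$. Then $f$ has at most $Cm$ zeros in $|\zeta|\leq5\rho$. If $|\zeta|\leq4\rho$ and $\zeta$ is at distance at least $\delta\in(0,\rho/2]$ from these zeros, then
\[
\log|f(\zeta)|\geq-Cm\log(\rho/\delta),\qquad|(f'/f)'(\zeta)|\leq Cm\delta^{-2}.
\]
The constant $C$ is absolute.
\end{lemm}

Next let $\mathcal O'\Subset\mathcal O$ be relatively compact open sets in dimension $D$. Let $\mathcal L=\operatorname{div}(a\nabla\cdot)+q$ have smooth coefficients near $\overline{\mathcal O}$, with $a$ real and positive definite. Write $\mathcal N(\mathcal O)$ for the kernel of $\mathcal L$ in $L^2(\mathcal O)$. The following lemma and its proof are those of Babu\v ska--Lipton \cite{BL}.

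\begin{lemm}\label{sing}
The restriction $\mathcal N(\mathcal O)\to\mathcal N(\mathcal O')$ satisfies $s_j\leq C\exp(-cj^{1/(D+1)})$. The constants depend only on the two sets and on bounds for $a$, $a^{-1}$ and $q$.
\end{lemm}
\begin{proof}
Factor it into $m$ restrictions between nested sets at mutual distance $c/m$. By Caccioppoli's inequality and the embedding $H_0^1(\mathcal O)\subset L^2$, each factor has $s_j\leq Cmj^{-1/D}$. This is at most $e^{-1}$ for $j=\lceil(eCm)^D\rceil$, and then the product has $s_{mj}\leq e^{-m}$.
\end{proof}

We also recall two classical results. If the coefficients are analytic, then in analytic coordinates
\begin{equation}\label{analytic}
\sup_{\mathcal O'}|\partial^\alpha u|\leq C^{|\alpha|+1}\alpha!\,\|u\|_{L^2(\mathcal O)},\qquad u\in\mathcal N(\mathcal O),
\end{equation}
see \cite{MN}. If $\mathcal O$ is connected and $B\subset\mathcal O$ is open and nonempty, there is $\vartheta\in(0,1)$ such that, with $L^2$ norms,
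\begin{equation}\label{small}
\|u\|_{\mathcal O'}\leq C\big(\|u\|_B+\|\mathcal Lu\|_{\mathcal O}\big)^\vartheta\big(\|u\|_{\mathcal O}+\|\mathcal Lu\|_{\mathcal O}\big)^{1-\vartheta},
\end{equation}
see \cite{LR}, \cite{ARRV}. As in \cite{LR}, we remove the parameter $\lambda$ by applying such estimates to $e^{\lambda t}u$ and $\mathcal L=\partial_t^2-P$.

The analyticity at infinity is used only in the next statement, whose proof is given at the end of the note. Let $c_0>0$ be small enough that $g=g_0$ and $V=0$ near $\{x\leq c_0\}$, and put $\Sigma=\{c_0/2<x<c_0\}$. We call $u$ \emph{outgoing} if $u=R(\lambda)f$, where $\lambda\notin\mathcal R$ and $f\in L^2_{\rm comp}$ vanishes on $\{x<c_0\}$.

\begin{prop}\label{ext}
Let $c_0$ be sufficiently small. For large $r$ there is a family $T(\lambda)$ of linear maps from $L^2(\Sigma)$ to functions on $\{0<x<c_0/2\}$, holomorphic in $|\lambda|\leq8r$ and independent of $g$ and $V$, with the following properties.

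$(i)$ If $u$ is outgoing, then $u=T(\lambda)(u|_\Sigma)$ on $\{x<c_0/2\}$.

$(ii)$ For $l=0,1$ and $\delta>0$, the norm of $\partial_x^lx^{i\lambda/2}T(\lambda):L^2(\Sigma)\to L^2(\{\delta<x<c_0/2\})$ is at most $C_\delta e^{Cr}$, with $C$ independent of $\delta$.

$(iii)$ For every $j$, $T$ is the sum of a holomorphic family of rank at most $j$ and a holomorphic family which satisfies $(ii)$ with the additional factor $\exp(-cj^{1/(d+2)})$.
\end{prop}

\subsection{A determinant}\label{s:det}
We use the volume of $g_0$ in $L^2$ norms and kernels, and choose $c_0$ so that $\overline\Omega$ does not meet $\{x\leq c_0\}$. Let $b$ be the density of $\vol_g$ with respect to $\vol_{g_0}$, and set
\[
\mathcal P=b(P-\lambda^2),\qquad G=R(\lambda)b^{-1}.
\]
Since $P$ is real and self-adjoint, analytic continuation gives
\begin{equation}\label{sym}
G(z,z')=G(z',z).
\end{equation}
Let $P_0$ be the operator associated with $(g_0,V_0)$ and put $R_0=(P_0+r^2)^{-1}$. Then $\|R_0\|\leq2r^{-2}$, and $R_0:L^2\to H^2_{\rm loc}$ is bounded uniformly in $r$. We have
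\[
\mathcal P=(P_0+r^2)+W,\qquad W=(bP-P_0)-(r^2+b\lambda^2).
\]
The function $b-1$ and the coefficients of $bP-P_0$ are $O(\eps)$ and supported in $\overline\Omega$. This remains true, with holomorphic dependence, when the coordinates of $\omega$ are complex of modulus at most $10$.

Let $0<\delta<c_0/4$ and $M_\delta=M\setminus\{x\leq\delta\}$. Let $\theta$ be a cutoff supported in $M_\delta$, equal to $1$ outside $\{x<2\delta\}$, and depending only on $x$. Define on $L^2(M_\delta)$
\[
K(\lambda,\omega)v=-1_{M_\delta}WR_0v+[P_0,\theta]\,T(\lambda)(R_0v|_\Sigma),\qquad|\lambda|\leq8r.
\]
Let $\omega$ be real, $\lambda\notin\mathcal R$, $f\in L^2(\Omega)$, $u=Gf$ and $v=(P_0+r^2)(\theta u)$. Then $\theta u=R_0v$ and $\mathcal P(\theta u)=f+[P_0,\theta]u$, so $v=f+Kv$ by Proposition \ref{ext}$(i)$. Hence, whenever $1-K$ is invertible,
\begin{equation}\label{formula}
1_\Omega G1_\Omega=1_\Omega R_0(1-K)^{-1}1_\Omega .
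\end{equation}

At $\lambda=ir$ the first term of $K$ is $O(\eps)$. The second has norm at most $C_\delta e^{Cr}(2\delta)^{r/2}$ by Proposition \ref{ext}$(ii)$. We fix $\delta$ so small that this tends to $0$. Then $\|K(ir,\omega)\|\leq1/2$ for small $\eps$ and large $r$.

On $L^2(M_\delta)$ we have $s_j(1_{M_\delta}R_0)\leq Cj^{-2/d}$. We split off a fixed finite rank part of this operator in the term $(r^2+b\lambda^2)1_{M_\delta}R_0$, and we split $T$ by Proposition \ref{ext}$(iii)$. This gives a decomposition, holomorphic in $(\lambda,\omega)$,
\[
K=K'+K'',\qquad\|K'\|\leq1/2,\qquad\operatorname{rank}K''\leq r^C,\qquad\|K''\|\leq e^{Cr}.
\]
Both $K$ and $K'$ are affine functions of the pair $(bP,b)$. Put
\[
D(\lambda,\omega)=\det\big((1-K')^{-1}(1-K)\big)=\det\big(1-(1-K')^{-1}K''\big).
\]
If $F$ has rank $N$, then $|\det(1+F)|$ and $|\det(1+F)|\,\|(1+F)^{-1}\|$ are at most $(1+\|F\|)^N$. Also $1/D=\det(1+(1-K)^{-1}K'')$. Therefore there is $p>1$ such that
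\begin{equation}\label{det}
|D|\leq e^{r^{p-1}},\qquad|D(ir,\omega)|\geq e^{-r^{p-1}},\qquad\|(1-K)^{-1}\|\leq e^{r^{p-1}}/|D|.
\end{equation}

Let $\omega$ be real. The leading Laurent coefficient of $G$ at a resonance solves the homogeneous equation in each variable. By unique continuation it does not vanish identically on $\Omega\times\Omega$. So by \eqref{formula} every resonance in $|\lambda|\leq5r$ is a zero of $D$, and Lemma \ref{cartan} gives
\begin{equation}\label{number}
\#\{\lambda\in\mathcal R:|\lambda|\leq5r\}\leq Cr^{p-1}.
\end{equation}
Moreover, for each $A$ and large $r$,
\begin{equation}\label{apriori}
\|1_\Omega G1_\Omega\|\leq e^{r^p}\quad\text{if }|\lambda|\leq3r\text{ and }\dist(\lambda,\mathcal R)\geq r^{-A}.
\end{equation}
Indeed, by \eqref{det} and Lemma \ref{cartan}, this bound holds outside the discs of radius $r^{-A-p}$ centered at the zeros of $D$. A component of the union of these discs has diameter less than $r^{-A}$. If it contains $\lambda$, it thus contains no resonance, and the maximum principle applies.

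\subsection{Proof of Theorem \ref{t:res}}
It suffices to treat countably many $A$ and $\chi$. We first prove \eqref{in}. Fix $A$ and an open set $\Omega'$ with $\supp\chi\subset\Omega'\Subset\Omega$. Put
\[
\eta=r^{-C_1},\qquad k=\lceil C_2\log_2r\rceil ,
\]
where $C_1$ and then $C_2>C_1$ will be fixed in Step 3, independently of Steps 1 and 2. The letters $i,j$ denote indices of coordinates of $\omega$ of generation $k$; there are at most $r^C$ of them. We write $\partial_i=\partial/\partial\omega_i$. We denote by $z_i$ the center of the corresponding bump $\varphi_i$, and put $B_i=B(z_i,2^{-k})$.

\smallskip
\emph{Step 1. The logarithmic derivatives are usually small.}
Let $A_1=p+2A+3$. Call a pair $(\lambda,\omega)$, with $r\leq|\lambda|\leq3r$ and $\omega$ real, \emph{good} if
\begin{equation}\label{good}
|D(\lambda,\omega)|\geq e^{-r^p}\qquad\text{and}\qquad|\partial_i\partial_j\log D(\lambda,\omega)|\leq r^{C_3}\quad\text{for all }i\neq j.
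\end{equation}
We claim that, for $C_3$ large, the other pairs have measure at most $r^{-A_1}$ for the product of area and probability.

For each $\omega$, the first condition fails on a set of area $O(r^{-\infty})$, by \eqref{det} and Lemma \ref{cartan}. For the second, fix $\lambda$ and all coordinates except $\omega_i,\omega_j$. Foliate the square $[-1,1]^2$ by segments of direction $(1,1)$. If a segment contains a point where the first condition holds, apply Lemma \ref{cartan} on the complex line through that point, with $\rho=1$ and $m=r^p$. For any $\delta_1\leq1/2$ we get
\[
|(\partial_i+\partial_j)^2\log D|\leq Cr^p\delta_1^{-2}
\]
outside a subset of the segment of length $Cr^p\delta_1$. The same holds in the direction $(1,-1)$, and $4\partial_i\partial_j=(\partial_i+\partial_j)^2-(\partial_i-\partial_j)^2$. Take for $\delta_1$ a large negative power of $r$, integrate, and sum over $i,j$. This proves the claim.

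In Steps 2 and 3 the pair $(\lambda,\omega)$ is good. In particular $\lambda\notin\mathcal R$, and $(1-K)^{-1}$ and $1_\Omega G1_\Omega$ have norm at most $e^{2r^p}$.

\smallskip
\emph{Step 2. The Hessian and the square of the Green function.}
Assume that $\dist(z_i,z_j)\geq\eta/2$. The two bumps have disjoint supports, so $\partial_i\partial_jK=\partial_i\partial_jK'=0$. Put
\[
X_i=-(\partial_iK)(1-K)^{-1},\qquad X_i'=-(\partial_iK')(1-K')^{-1}.
\]
Then $\|X_i'\|\leq C$, and $X_i-X_i'$ has rank at most $r^C$. Differentiating the determinant gives $\partial_i\log D=\tr(X_i-X_i')$, and then
\begin{equation}\label{hess}
\partial_i\partial_j\log D=-\tr\big(X_iX_j-X_i'X_j').
\end{equation}
The range of $X_i$ lies in $L^2(B_i)$, and $X_i=(\partial_i\mathcal P)G$ on $L^2(\Omega)$ by \eqref{formula}.

For $f\in L^2(B_j)$, the function $Gf$ solves $\mathcal Pu=0$ in $B(z_i,\eta/4)$. We shall have $\eta\leq1/r$, so this equation has bounded coefficients after rescaling to a unit ball. Lemma \ref{sing} and the interior $H^2$ estimate give
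\[
s_l(X_iX_j)\leq\exp\big(Cr^p-cl^{1/(d+1)}\big).
\]
Hence $X_iX_j$ is within distance $1$, in trace norm, of an operator of rank $r^C$. The same is then true of $X_i'X_j'$. As this last operator has bounded norm, its trace norm is at most $r^C$. From \eqref{good} and \eqref{hess} we obtain $|\tr(X_iX_j)|\leq r^C$.

Let us compute this trace. The bilinear form of $\mathcal P$ is
\[
\int\big(g(\nabla u,\nabla v)+\kappa uv\big)\,d\vol_g,\qquad\kappa=V-E_0-\lambda^2.
\]
So that of $\partial_i\mathcal P$ is $\eps\int\varphi_i\,q_i(u,v)\,d\vol_g$. Here $q_i(u,v)=uv$ in the model \eqref{potential}. In the model \eqref{metric}, $q_i=q_S$, where $S$ is the tensor attached to $i$ and
\[
q_S(u,v)=-S(\nabla u,\nabla v)+\tfrac12(\tr_gS)\big(g(\nabla u,\nabla v)+\kappa uv\big).
\]
Let $\Theta_{ij}(z,z')=(q_i\otimes q_j)(G,G)$, where $q_i$ acts in $z$ and $q_j$ acts in $z'$. The kernel $G$ is smooth on $B_i\times B_j$. Using \eqref{sym} and integrating by parts, we find
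\begin{equation}\label{key}
\eps^2\Big|\iint\varphi_i(z)\varphi_j(z')\,\Theta_{ij}(z,z')\,d\vol_g(z)\,d\vol_g(z')\Big|=|\tr(X_iX_j)|\leq r^C .
\end{equation}

For potentials, $\Theta_{ij}=G^2$. For metrics we claim that, at each pair of distinct points of $\Omega$,
\begin{equation}\label{alg}
\max_{l,l'}|(q_{S_l}\otimes q_{S_{l'}})(G,G)|\geq c\,|G|^2 .
\end{equation}
Choose orthonormal frames. Let $J$ be the square matrix of size $d+1$ obtained by applying $(\nabla,\sqrt\kappa)$ to $G$ in each variable. Since $|\kappa|\geq1$ we have $|J|\geq|G|$, and
\[
(q_S\otimes q_{S'})(G,G)=\tr(Q_SJQ_{S'}J^T),\qquad Q_S=\begin{pmatrix}-S+\frac12(\tr S)I&0\\0&\frac12\tr S\end{pmatrix}.
\]
By homogeneity and compactness, it suffices to show that $J=0$ if these traces vanish for all real symmetric $S,S'$. They then vanish for complex ones too.

Suppose that $\zeta=(\zeta',\zeta_0)\in\xC^{d+1}$ satisfies $\zeta^TQ_S\zeta=0$ for all $S$. Then $\zeta'\zeta'^T=\frac12(\zeta'^T\zeta'+\zeta_0^2)I$. Comparing ranks gives $\zeta'=0$, because $d\geq2$, and hence $\zeta=0$. Now take $S'=ee^T$ with $e^Te=0$. The preceding remark, applied to $\zeta=J\binom e0$, shows that this vector is zero. Such vectors $e$ span $\xC^d$, so the first $d$ columns of $J$ vanish. Taking $S'=I$ shows in the same way that the last column vanishes. This proves \eqref{alg}.

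\smallskip
\emph{Step 3. From averages to the operator norm.}
Let $\Omega_t$ be the $t$-neighborhood of $\Omega'$, with $\Omega_0=\Omega'$, and fix $t_0>0$ with $\Omega_{t_0}\Subset\Omega$. Put $\mathcal M(t)=\|1_{\Omega_t}G1_{\Omega_t}\|$. We may assume that $\mathcal M(0)\geq1$. Divide $[0,t_0]$ into $m=\lceil4r^p\rceil$ equal parts. Since $\mathcal M(t_0)\leq e^{2r^p}$, there is $t$ with
\[
\mathcal M(t+t_0/m)\leq2\mathcal M,\qquad\text{where }\mathcal M:=\mathcal M(t).
\]
Let $\theta_1\in C_0^\infty(\Omega_{t+t_0/m})$ equal $1$ on $\Omega_t$, with gradient $O(m)$. Caccioppoli's inequality gives $\|\theta_1Gf\|_{H^1}\leq r^C\mathcal M\|f\|$ for $f\in L^2(\Omega_t)$.

Partition $\Omega_t$ into Borel cells $Y$ of diameter at most $\eta$, each within distance $\eta$ of a bounded number of others. By H\"older's inequality and the embedding $H^1\subset L^{2d/(d-1)}$,
\[
\|1_YG1_{Y'}\|\leq\eta^{1/2}r^C\mathcal M .
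\]
Fix $C_1$ so that $\eta\leq\min(1/r,t_0/m)$, and so that the sum of the blocks with $\dist(Y,Y')<\eta$ has norm at most $\mathcal M/2$. The sum of the other blocks then has norm at least $\mathcal M/2$. Consequently there are $z,z'\in\Omega_t$ with
\[
\dist(z,z')\geq\eta,\qquad|G(z,z')|\geq c\mathcal M .
\]

The balls of radius $\eta/2$ about $z$ and $z'$ are disjoint and lie in $\Omega_{t+t_0/m}$. Apply interior elliptic estimates in each variable in turn. They bound the derivatives of $G$ of order at most two in each variable by $\eta^{-C}\mathcal M$ on $B(z,\eta/4)\times B(z',\eta/4)$.

Choose $i,j$ with $z_i,z_j$ within $2^{-k}$ of $z,z'$ and with $|\Theta_{ij}(z,z')|\geq c\mathcal M^2$; for metrics this uses \eqref{alg}. We have $|\nabla\Theta_{ij}|\leq\eta^{-C}\mathcal M^2$ on the product of balls above. So if $C_2$ is large enough,
\[
|\Theta_{ij}-\Theta_{ij}(z,z')|\leq\tfrac12|\Theta_{ij}(z,z')|\quad\text{on }B_i\times B_j.
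\]
Then \eqref{key} yields $c\,\eps^22^{-2k\nu(2^k)-2kd}\mathcal M^2\leq r^C$. Since $\nu(2^k)\leq C\nu(r)$, we have proved that
\begin{equation}\label{atgood}
\|1_{\Omega'}G1_{\Omega'}\|\leq r^{C\nu(r)}\quad\text{at every good pair}.
\end{equation}

\smallskip
\emph{Step 4. Conclusion in $\Omega$.}
Let $r$ run through the powers of $2$. By Step 1, Markov's inequality and the Borel--Cantelli lemma, for almost every $\omega$ and all large $r$ the set of $\lambda$ such that $(\lambda,\omega)$ is not good has area at most $r^{1-A_1}$.

Let $|\lambda|$ be large with $\dist(\lambda,\mathcal R)\geq|\lambda|^{-A}$, and choose $r$ with $1.2r\leq|\lambda|\leq2.8r$. On the disc of center $\lambda$ and radius $r^{-A-1}$, the function $\log\|1_{\Omega'}G1_{\Omega'}\|$ is subharmonic, and it is at most $r^p$ by \eqref{apriori}. The mean value inequality and \eqref{atgood} bound its value at the center by
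\[
C\nu(r)\log r+r^p\,r^{1-A_1}\,r^{2A+2}=C\nu(r)\log r+1 .
\]
This is \eqref{in}.

\smallskip
\emph{Step 5. Conclusion outside $\Omega$.}
Let $B\Subset\Omega$ be a ball and let $K_0$ be a compact set containing $B$ and $\supp\chi$. Apply Proposition \ref{ext} with $r=|\lambda|$ and a smaller $c_0$, such that $K_0$ does not meet $\{x\leq c_0\}$. For $f\in L^2(K_0)$ and $u=Gf$ it gives
\[
\|u\|_{L^2(M_{c_0/4})}\leq e^{C|\lambda|}\|u\|_{L^2(M_{c_0/2})}.
\]
Apply \eqref{small} to $e^{\lambda t}u$, with $\mathcal O=(-2,2)\times M_{c_0/4}$ and $\mathcal O'=(-1,1)\times M_{c_0/2}$. The preceding bound allows us to absorb the last factor, and we get
\[
\|u\|_{L^2(K_0)}\leq e^{C|\lambda|}\big(\|u\|_{L^2(B)}+\|f\|\big).
\]
Using this twice, with a transposition \eqref{sym} in between, we obtain
\[
\|1_{K_0}G1_{K_0}\|\leq e^{C|\lambda|}\big(1+\|1_BG1_B\|\big).
\]
So \eqref{out} follows from \eqref{in}. \qed

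\subsection{Proof of Theorem \ref{t:comp} and Corollary \ref{c:baire}}
By \eqref{number}, for large $j$ there is $r_j\in[j,j+1]$ such that the circle $|\lambda|=r_j$ is at distance at least $r_j^{-p}$ from $\mathcal R$. The bounds \eqref{in} and \eqref{out} hold on these circles. Fix $a>0$ with $P+a^2\geq1$, so that $R(\lambda)=\int_0^\infty e^{i\lambda t}U(t)\,dt$ for $\im\lambda\geq a$.

$(i)$ Let $(f_0,f_1)$ be distributions with compact support in $\Omega$ which annihilate the Cauchy data of all resonant waves. For $\phi\in C_0^\infty(\Omega)$ put
\[
H(\lambda)=\langle f_0,R(\lambda)\phi\rangle-i\lambda\langle f_1,R(\lambda)\phi\rangle .
\]
The product of $H$ with any polynomial has no residues, so $H$ is entire. By \eqref{in} and elliptic regularity, $|H|\leq\exp(C\log^2r_j)$ on the circles. Thus $H$ has order zero.

As $y\to+\infty$ we have $y^2R(iy)\phi\to\phi$ in $C^\infty$, so $H(iy)\to0$. By the Phragm\'en--Lindel\"of principle, an entire function of order less than $1/2$ which is bounded on a ray is constant. Hence $H=0$. The limit of $yH(iy)$ gives $\langle f_1,\phi\rangle=0$ for all $\phi$, so $f_1=0$. The limit of $y^2H(iy)$ then gives $f_0=0$. The Hahn--Banach theorem concludes.

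$(ii)$ We have
\begin{equation}\label{contour}
\int\psi(t)\chi U(t)\chi\,dt=\frac1{2\pi}\int_{\im\lambda=a}\hat\psi(\lambda)\chi R(\lambda)\chi\,d\lambda .
\end{equation}
If $\psi$ is Gevrey of order $\sigma$, then $|\hat\psi(\lambda)|\leq C\exp(-c|\lambda|^{1/\sigma})$ in the half plane $\im\lambda\leq a$. Close the contour by the lower arc of $|\lambda|=r_j$. By \eqref{in} the integral over the arc tends to $0$, and the residue theorem gives the result.

$(iii)$ Let $\phi\in L^2(K)$ annihilate all resonant states. Then $\langle\phi,R(\lambda)f\rangle$ is entire. By \eqref{out} it has exponential type at most some $t_K$ independent of $f$ and $\phi$. The Paley--Wiener theorem, applied on the line $\im\lambda=a$, gives $\langle\phi,U(t)f\rangle=0$ for $t>t_K$. \qed

\begin{proof}[Proof of Corollary \ref{c:baire}]
The space $\mathcal G$ is open in an affine Fr\'echet space, so it is a Baire space. Its elements are even asymptotically hyperbolic metrics. By \cite{MM}, \cite{Gu} their resolvents $R_g(\lambda):y_1^NL^2\to y_1^{-N}H^2$ are meromorphic in $\im\lambda>-N$. A small change of $g$ in $\mathcal G$ changes $\Delta_g$ by a small operator from $y_1^{-N}H^2$ to $y_1^NL^2$. By a Neumann series and elliptic regularity, for $f\in C_0^\infty(M)$ the function $R_g(\lambda)f\in C^\infty(M)$ is therefore continuous in $g$, uniformly for $\lambda$ in a compact set without poles.

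Fix $\phi\in C^\infty(M)$ and a continuous seminorm $|\cdot|$. Consider the set of $g$ for which $|\phi-u|<1$ for some finite sum $u$ of resonant states. It is open, because $u$ is a sum of contour integrals of the resolvent.

It is also dense. Indeed, metrics equal to $g_0$ near infinity are dense in $\mathcal G$. Each of them can serve as the metric $g_0$ in \eqref{metric}, with $V_0=0$, with $\eps$ arbitrarily small, and with $\Omega$ containing the compact set on which the seminorm depends. Theorem \ref{t:comp}$(i)$ then applies. It remains to intersect over a countable dense set of $\phi$ and a countable basis of seminorms.
\end{proof}

\subsection{Proof of Theorem \ref{t:count}}
Let $\chi\in C_0^\infty(\Omega;[0,1])$, and let $\beta\in C^\infty(\xR;[0,1])$ be supported in a compact interval $I\subset(0,1)$. Let $0<\tau_0<\tau\leq\log r$, with $\tau_0$ fixed. Choose $\psi_0\in C_0^\infty((-\tau_0,\tau_0))$, Gevrey of order $4/3$ and equal to $1$ near $0$. Put
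\[
\psi(t)=\frac{\psi_0(t-\tau)}{2\pi}\int e^{i\lambda(t-\tau)}\lambda\beta(\lambda/r)\,d\lambda .
\]
On the real axis, $\hat\psi(\lambda)=e^{-i\tau\lambda}\lambda\beta(\lambda/r)+O(r^{-\infty}\langle\lambda\rangle^{-\infty})$. Writing $\hat\psi$ as a convolution, we also get, for all complex $\lambda$,
\begin{equation}\label{psi}
|\hat\psi(\lambda)|\leq Cr^2\exp\big(\tau\im\lambda+\tau_0|\im\lambda|-c\dist(\lambda,rI)^{3/4}\big).
\end{equation}
By the spectral theorem, the left side of \eqref{contour} equals $\frac i2X+O(r^{-\infty})$, where
\[
X=\chi e^{-i\tau\sqrt P}\beta(\sqrt P/r)\chi .
\]
By Egorov's theorem, $X^*X$ is a semiclassical pseudodifferential operator with parameter $1/r$ and principal symbol
\[
a_\tau=\beta(|\xi|_g)^2\,\chi^2\,(\chi\circ\Phi^\tau)^2,
\]
where $\Phi^\tau$ is the unit speed geodesic flow. This holds for fixed $\tau$. It also holds for $\tau=c_1\log r$ with $c_1$ small, in a symbol class which loses at most $r^{1/4}$ per derivative. In both cases $\|X\|^2=\sup a_\tau+o(1)$. For fixed $\tau$, the semiclassical Weyl law shows that $X$ has at least $(r/2\pi)^d(\vol\{a_\tau=1\}-o(1))$ singular values greater than $1/2$. For these facts see \cite{Z1} and \cite{BR}.

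$(i)$ Let $\tau$ be fixed. By \eqref{number} there is $\ell\in[\frac12\log^3r,\log^3r]$ such that the curve $\dist(\lambda,rI)=\ell$ stays at distance $r^{-p}$ from $\mathcal R$. In \eqref{contour}, replace the part of the line inside this curve by the lower arc of the curve. The integral over the new contour tends to $0$, by \eqref{in} and \eqref{psi}, because $\ell^{3/4}\gg\nu(r)\log r$.

So $X$ is within $o(1)$ of an operator whose rank is at most the total multiplicity of the enclosed resonances. These lie in $\re\lambda>0$ and are counted by $N(r)$, as are their images under the symmetry $\lambda\mapsto-\bar\lambda$. Hence
\[
\liminf_{r\to\infty}r^{-d}N(r)\geq2(2\pi)^{-d}\vol\{a_\tau=1\}.
\]
Now let $\{\chi=1\}$ exhaust $\Omega$, let $\{\beta=1\}$ exhaust $(0,1)$, and let $\tau\to0$.

$(ii)$ Take $\chi=1$ near the geodesic ray, $I\subset(1/2,1)$, $\max\beta=1$ and $\tau=c_1\log r$. Then $\|X\|\to1$. Suppose there is no resonance with $r/4\leq\re\lambda\leq2r$ and $\im\lambda\geq-C_4\nu(r)-1$. Push the part $r/3\leq\re\lambda\leq3r/2$ of the line in \eqref{contour} down to $\im\lambda=-C_4\nu(r)$. By \eqref{in}, with $A=1$, and \eqref{psi},
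\[
\|X\|\leq r^{C\nu(r)}e^{-C_4\nu(r)(\tau-\tau_0)}+o(1),
\]
with $C$ independent of $C_4$. This is impossible for large $r$ if $c_1C_4>2C$. \qed

\subsection{Proof of Proposition \ref{ext}}
We first smooth the data. Choose shells $\Sigma''\Subset\Sigma'\Subset\Sigma$ defined by intervals in $x$. Let $\mathcal L=\partial_t^2+\Delta_{g_0}+E_0$, $\mathcal O=(-2,2)\times\Sigma$ and $\mathcal O'=(-1,1)\times\Sigma'$. Let $\Pi$ be the orthogonal projection of $L^2(\mathcal O)$ onto $\mathcal N(\mathcal O)$, and let $\varrho$ be the restriction to $\mathcal N(\mathcal O')$. Put
\[
\mathcal S(\lambda)u=\big(\varrho\,\Pi(e^{\lambda t}u)\big)\big|_{t=0}.
\]
This family is entire, and $\mathcal S(\lambda)u=u$ on $\Sigma'$ if $(P-\lambda^2)u=0$ on $\Sigma$. By \eqref{analytic},
\begin{equation}\label{S}
\sup_{\Sigma''}|\partial^\alpha\mathcal S(\lambda)u|\leq e^{Cr}C^{|\alpha|}\alpha!\,\|u\|_{L^2(\Sigma)}\qquad(|\lambda|\leq8r).
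\end{equation}
We shall define $T(\lambda)$ by composing $\mathcal S(\lambda)$ with a holomorphic family of linear maps, and deduce $(ii)$ from \eqref{S} alone. Then $(iii)$ follows by splitting $\varrho$ according to Lemma \ref{sing}.

Let $s=\lceil64r\rceil$. Choose a cutoff $\chi(x)$ equal to $1$ for $x\leq c_0/2$ and to $0$ for $x\geq c_0$, with $\chi'$ supported in $\Sigma''$ and $|\chi^{(l)}|\leq(Cs)^l$ for $l\leq s+2$; see \cite[Theorem 1.4.2]{H}.

In case (E), let $R_{\rm free}$ be the free resolvent. An outgoing $u$ satisfies $\chi u=R_{\rm free}(\lambda)[-\Delta,\chi]u$, by continuation from the upper half plane. We set $T(\lambda)=R_{\rm free}(\lambda)[-\Delta,\chi]\mathcal S(\lambda)$. The kernel of $R_{\rm free}$ is $e^{i\lambda|z-z'|}$ times a polynomial in $\lambda$ and $|z-z'|^{-1}$, and $x^{i\lambda/2}=e^{-i\lambda|z|}$. This gives $(ii)$.

In case (H), write $\partial=\partial_x$ and $\gamma=\partial\log\sqrt{\det h}$. If $u$ is outgoing, then $F=x^{i\lambda/2-n/4}u$ is smooth on $[0,c_0)\times\partial M$. A direct computation gives the equation $L(\lambda)F=0$, where $L(\lambda)$ is the Vasy operator
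\[
L(\lambda)=L_0-i\lambda\big(\partial+\tfrac12\gamma\big),\qquad L_0=x\partial^2+\partial+\tfrac14\Delta_{h(x)}+\gamma x\partial+\tfrac n4\gamma .
\]
Differentiating $s$ times raises the coefficient of $\partial$ by $s$. This is the mechanism behind the threshold in \cite{V} and the energy estimates of Warnick \cite{W}. We need it with constants uniform in $s$, which analyticity and an exponential weight provide.

From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to
\[
\mathcal H=L^2\big((0,c_0)\times\partial M,\ e^{2\mu x}dx\,d\vol_{h(0)}\big),\qquad\mu=\Lambda s,
\]
and $|\cdot|_0$ is the $L^2$ norm on $\{x=0\}$.

\begin{lemm}\label{energy}
There is $\Lambda\geq1$ such that, if $c_0\leq1/(4\Lambda)$ and $s$ is large, then
\[
s\|\partial^{s+1}w\|\leq2\|\partial^sL_0w\|\qquad\text{for all }w\in C_0^\infty([0,c_0)\times\partial M).
\]
\end{lemm}
\begin{proof}
For $f$ smooth with compact support in $[0,c_0)\times\partial M$ we have $-\re\langle\partial f,f\rangle=\mu\|f\|^2+\frac12|f|_0^2$. Hence
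\begin{equation}\label{hardy}
\mu\|f\|\leq\|\partial f\|,\qquad\mu|f|_0^2\leq2\|\partial f\|^2 .
\end{equation}
Let $e$ be a coefficient with $|\partial^le|\leq C^{l+1}l!$. Then $\binom sl|\partial^le|\leq C(Cs)^l$. By Leibniz's formula, \eqref{hardy} and summation of a geometric series, we get for large $\Lambda$
\begin{equation}\label{leib}
\|\partial^s(ef)\|\leq C\|\partial^sf\|,\qquad\|\partial[\partial^s,e]f\|\leq Cs\|\partial^sf\|,
\end{equation}
with $C$ independent of $s$ and $\Lambda$.

Write $\frac14\Delta_{h(x)}=\operatorname{div}(e\nabla\cdot)+e_1\cdot\nabla$. Here the divergence and gradient are those of $h(0)$, the coefficients are analytic, and $e$ is symmetric and positive definite. Put $v=\partial^sw$. We take the real part of the scalar product of $\partial^sL_0w$ with $\partial v$.

The terms $x\partial^2+\partial$ contribute
\[
\re\langle x\partial^2v+(s+1)\partial v,\partial v\rangle=(s+\tfrac12)\|\partial v\|^2-\mu\|\sqrt x\,\partial v\|^2\geq\tfrac34s\|\partial v\|^2 .
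\]
The divergence term contributes $-\re\langle e\nabla v+\rho,\partial\nabla v\rangle$, where $\rho=[\partial^s,e]\nabla w$. An integration by parts in $x$ gives
\[
-\re\langle e\nabla v,\partial\nabla v\rangle\geq(c\mu-C)\|\nabla v\|^2+c|\nabla v|_0^2 .
\]
By \eqref{hardy} and \eqref{leib} we have $\|(\partial+2\mu)\rho\|\leq Cs\|\nabla v\|$ and $|\rho|_0^2\leq Cs\|\nabla v\|^2$. Another integration by parts therefore gives
\[
|\langle\rho,\partial\nabla v\rangle|\leq\|(\partial+2\mu)\rho\|\,\|\nabla v\|+|\rho|_0|\nabla v|_0\leq Cs\|\nabla v\|^2+c|\nabla v|_0^2 .
\]
So for large $\Lambda$ the divergence term contributes at least $s\|\nabla v\|^2$.

The remaining terms have order at most one. By \eqref{hardy} and \eqref{leib} their contribution is at most $C(\|\partial v\|+\|\nabla v\|)\|\partial v\|$ in absolute value. For large $s$ we conclude that $\re\langle\partial^sL_0w,\partial v\rangle\geq\frac s2\|\partial v\|^2$, which proves the lemma.
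\end{proof}

By Lemma \ref{energy} there is an operator $\mathcal E$ on $\mathcal H$, of norm at most $2/s$, such that $\mathcal E\partial^sL_0w=\partial^{s+1}w$ for all $w$ as in the lemma. Let $\mathcal If(x)=-\int_x^{c_0}f$. By \eqref{hardy}, $\|\mathcal I\|\leq1/\mu$. By \eqref{leib}, the operator $\mathcal B=\partial^s(\partial+\frac12\gamma)\mathcal I^{s+1}$ has norm at most $2$ for large $s$. Thus $\|\lambda\mathcal E\mathcal B\|\leq1/2$ for $|\lambda|\leq8r$. Since $\mathcal E\partial^sL(\lambda)w=(1-i\lambda\mathcal E\mathcal B)\partial^{s+1}w$, we obtain
\[
w=\mathcal I^{s+1}(1-i\lambda\mathcal E\mathcal B)^{-1}\mathcal E\,\partial^sL(\lambda)w .
\]
For $w=\chi F$ we have $L(\lambda)w=[L(\lambda),\chi]F$. Hence $(i)$ holds with
\[
T(\lambda)=x^{n/4-i\lambda/2}\,\mathcal I^{s+1}(1-i\lambda\mathcal E\mathcal B)^{-1}\mathcal E\,\partial^s[L(\lambda),\chi]\,x^{i\lambda/2-n/4}\mathcal S(\lambda).
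\]

The commutator is supported in $\Sigma''$, where the $l$-th derivative of $x^{i\lambda/2-n/4}$ is at most $e^{Cr}C^ll!$. Using \eqref{S}, the bounds on $\chi$ and $\mu c_0\leq s/4$, we get
\[
\big\|\partial^s[L(\lambda),\chi]\,x^{i\lambda/2-n/4}\mathcal S(\lambda)u\big\|\leq e^{Cr}(Cs)^{s+2}\|u\|_{L^2(\Sigma)} .
\]
Finally $\|\partial^l\mathcal I^{s+1}\|\leq s^{-s}$ for $l=0,1$, and $s\leq65r$. This gives $(ii)$ and completes the proof. \qed

\end{document}
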